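\documentclass[a4paper,oneside,10pt]{amsart}
\usepackage[text={420pt,660pt},centering]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\bbE}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\calD}{\mathcal D}
\newcommand{\calE}{\mathcal E}
\newcommand{\calG}{\mathcal G}
\newcommand{\calH}{\mathcal H}
\newcommand{\trel}{t_{\rm rel}}
\newcommand{\tint}{\tau_{\rm int}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Ann}{Ann}

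\begin{document}

\title[Dynamical exponents exceed the Li--Sokal bound]{Dynamical critical exponents of planar random-cluster models exceed the Li--Sokal bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Li--Sokal bound states that the dynamical critical exponent of the Swendsen--Wang algorithm satisfies $z\ge\alpha/\nu$. We prove that on the square lattice this inequality is strict for every cluster-weight $2<q\le4$, for the heat-bath, Chayes--Machta and Swendsen--Wang dynamics. In particular, $z>1$ for the four-state Potts model and $z>2/5$ for the three-state Potts model.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
The static critical behaviour of the planar random-cluster model is now largely understood. Chen, Duminil-Copin, He, Jacopin, Krachun, Manolescu and Xia \cite{CDH} computed the critical exponents at $q=4$, among them $\alpha=\nu=2/3$. Conformal invariance has since been announced for $q=4$ in \cite{ADH} and for $1\le q\le4$ in \cite{OAI}, and Pei \cite{Pei} deduced the thermal exponents for $q<4$, using work of Liu, Wu and Zhuang \cite{LWZ}. These results leave out the \emph{dynamical} exponent $z$, which describes the growth $n^z$ of the relaxation time of a critical system of side $n$.

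The simplest theory of critical slowing down, due to van Hove, predicts $z$ from the static exponents. It assumes that the slow variable relaxes in a time proportional to its susceptibility; see \cite{HH}. For dynamics on edges, the slow variable is the energy and its susceptibility is the specific heat, so the prediction is $z=\alpha/\nu$. In 1989, Li and Sokal \cite{LS} proved the inequality $z\ge\alpha/\nu$ for the Swendsen--Wang algorithm \cite{SW}. Their argument also applies to the heat-bath dynamics of Sweeny \cite{Swe} and to the Chayes--Machta algorithm \cite{CM}.

Whether the bound is sharp has been the subject of many simulations. For the three- and four-state Potts models, Salas and Sokal \cite{SS96,SS97} found that the ratio of the autocorrelation time to the specific heat grows slowly, either as a logarithm or as a small power. Later data for the Chayes--Machta algorithm favoured a small power \cite{GOPS}, while data for the heat-bath dynamics were compatible with $z=\alpha/\nu$ \cite{DGS}. To our knowledge, no rigorous lower bound better than the specific heat was available in this setting. For the single-spin dynamics of the Ising model, the van Hove bound was improved to $z\ge2$ by Masaoka, Soejima and Watanabe \cite{MSW}. Their proof relies on the locality of the updates, which the dynamics above lack. For upper bounds, we refer to Gheissari and Lubetzky \cite{GL1,GL2}.

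In this paper we show that the Li--Sokal bound fails to be sharp by a power of $n$, in the whole range $2<q\le4$ in which the transition is continuous and $\alpha>0$.

\subsection{Main results for the random-cluster model}
The random-cluster measure on a finite graph $G=(V,E)$ gives to $\omega\in\{0,1\}^E$ a probability proportional to
\[
\big(\tfrac p{1-p}\big)^{|\omega|}q^{k(\omega)},
\]
where $|\omega|$ is the number of open edges and $k(\omega)$ the number of clusters. Boundary conditions are imposed by identifying boundary vertices. We work on the torus $\T_n=(\Z/n\Z)^2$ and on the box $\Lambda_n=[-n,n]^2\cap\Z^2$. The critical point is $p_c=\sqrt q/(1+\sqrt q)$. We write $\xi(p)$ for the correlation length, with $\xi(p_c)=\infty$. For $2<q\le4$, set
\[
\kappa:=\frac{4\pi}{\arccos(-\sqrt q/2)},\qquad \iota:=\frac{3\kappa}8-1\in[\tfrac12,1),\qquad \nu:=\frac1{2-\iota},\qquad \alpha:=2-2\nu,
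\]
so that $\alpha/\nu=2-2\iota$. By \cite{CDH,Pei}, $\nu$ and $\alpha$ are the exponents of the correlation length and of the specific heat.

We consider three Markov chains, all reversible for the random-cluster measure.
\begin{itemize}
\item \emph{Heat-bath.} Each edge is resampled at rate one, conditionally on all the others.
\item \emph{Chayes--Machta.} At each step, clusters are declared active independently with probability $1/q$. The edges with two active endpoints are then resampled as Bernoulli variables of parameter $p$.
\item \emph{Swendsen--Wang}, for integer $q$. At each step, clusters receive independent uniform colours in $\{1,\dots,q\}$. The edges whose endpoints have the same colour are then resampled as Bernoulli variables of parameter $p$.
\end{itemize}
If $\calE$ is the Dirichlet form of the chain, the \emph{relaxation time} (the inverse spectral gap) and the \emph{integrated autocorrelation time} of an observable $F$ are
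\begin{equation}\label{eq:var}
\trel=\sup_f\frac{\Var(f)}{\calE(f)},\qquad \tint(F)=\sup_f\frac{\Cov(f,F)^2}{\calE(f)\Var(F)}.
\end{equation}
The latter is the integral, or the sum, over non-negative times of the normalised autocorrelation of $F$ at equilibrium.

\begin{theorem}\label{thm:main}
Fix $2<q\le4$. There exist $c,\eps>0$ such that, for each of the dynamics above and every $p\in[\frac12,\frac34]$, on $\T_n$ or on $\Lambda_n$ with arbitrary boundary conditions,
\[
\trel\ge c\,\min\{n,\xi(p)\}^{\alpha/\nu+\eps}.
\]
In particular, at $p=p_c$ we have $z:=\liminf_n\log\trel/\log n>\alpha/\nu$.
\end{theorem}

The slowdown is visible on the energy itself, which is the observable measured in simulations. Let $C_H(n):=\Var(|\omega|)/n^2$ be the specific heat of $\T_n$.

\begin{theorem}\label{thm:int}
Fix $2<q\le4$. There exist $c,\eps>0$ such that, for each of the dynamics above on $\T_n$ at $p=p_c$,
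\[
\tint(|\omega|)\ge c\,n^{\eps}\,C_H(n).
\]
\end{theorem}

The $\eps$ given by the proof is very small, and we do not show that $\log\trel/\log n$ converges. The recent preprints cited above enter only through Proposition~\ref{prop:iota} below and the value of $\nu$. For $q=4$, the only one needed is \cite{CDH}.

\subsection{Main results for the Potts models}
The Swendsen--Wang chain on spins alternates the same two conditional expectations as the chain on edges, in the opposite order. The two chains therefore have the same non-zero eigenvalues. With $p=1-e^{-\beta}$ and $\xi(p)=|p-p_c|^{-\nu+o(1)}$, Theorem~\ref{thm:main} gives the following.

\begin{theorem}\label{thm:potts}
There exist $c,\eps>0$ such that the Swendsen--Wang dynamics of the $q$-state Potts model, on $\T_n$ or on $\Lambda_n$ with free or monochromatic boundary conditions, satisfies
\[
\trel\ge c\,n^{2/5+\eps}\quad(q=3),\qquad\qquad \trel\ge c\,n^{1+\eps}\quad(q=4)
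\]
at $\beta=\beta_c$. For $\beta\ne\beta_c$ close to $\beta_c$ and $n$ large enough, the relaxation time is at least $|\beta-\beta_c|^{-1/3-\eps}$ when $q=3$, and at least $|\beta-\beta_c|^{-2/3-\eps}$ when $q=4$.
\end{theorem}

\subsection*{Structure of the paper}
The Li--Sokal bound comes from taking $f=|\omega|$ in \eqref{eq:var}. We use instead a hierarchical function: count the open edges in small blocks, add up neighbouring blocks, truncate the sums, and repeat. A truncation that acts with probability $P$ removes a fraction of order $P$ of the Dirichlet form. We show that it can be chosen to remove a much smaller fraction of the response to distant boundary conditions. The reason is that distant boundary conditions change the local law by a \emph{bounded} density, while the block sums have Gaussian tails. For a Gaussian field the density would be unbounded, and there would be no gain. A fixed gain at each scale produces the factor $n^\eps$.

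The main difficulty is to keep the fluctuations of the block sums comparable to their response, uniformly over the scales. This uses $\iota<1$, together with a quantitative form of the FKG inequality which may be of independent interest.

Section~\ref{sec:prelim} collects the inputs. Section~\ref{sec:fkg} contains the quantitative FKG inequality. The test function is built in Section~\ref{sec:test}, and the theorems are deduced in Section~\ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Fix $q\in(2,4]$ and $p\in[\frac12,\frac34]$. Unless stated otherwise, constants depend on $q$ only. We write $\phi$ for the infinite-volume measure and $\phi^\xi_\Lambda$ for the measure on $\Lambda$ with boundary conditions $\xi$, where $0$ stands for free and $1$ for wired. Let $\Lambda_r(x)=x+\Lambda_r$ and $\Ann_x(r,R)=\Lambda_R(x)\setminus\Lambda_r(x)$, with $x$ omitted when $x=0$. An edge lies in a region if its midpoint does. We omit integer parts.

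A measure $\mu$ is \emph{admissible at scale $R$} if $\mu=\phi$, or if $\mu$ is the random-cluster measure of a finite graph obtained from $\Lambda_R$ by attaching edges and vertices, and making identifications, only along $\partial\Lambda_R$. If $\zeta$ is a configuration on some set of edges, $\mu[\,\cdot\,|\,\zeta]$ denotes the conditional measure. These measures satisfy the FKG inequality and are stochastically increasing in $\zeta$. We also use the domain Markov property, the comparison between boundary conditions, and the supermodularity
\begin{equation}\label{eq:supermod}
k(\omega\vee\omega')+k(\omega\wedge\omega')\ge k(\omega)+k(\omega').
\end{equation}
See \cite{Gri} for all of these. For a function $h$, set $\osc(h):=\max h-\min h$ and
\[
\calD_\mu(h):=\sum_e\mu\big[(\nabla_eh)^2\big],\qquad \calD:=\calD_\phi,
\]
where $\nabla_eh$ is the value of $h$ with $e$ open minus its value with $e$ closed.

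\subsection{Qualitative properties of the critical window}
Let $L(p)$ be the characteristic length of \cite{DM}. It satisfies $L(p)\asymp\xi(p)$ by \cite[Theorem~1.3]{DM}, and $L(p_c)=\infty$.

\begin{proposition}[RSW \cite{DST,DM}]\label{prop:rsw}
For every $\rho\ge1$ there exists $c>0$ such that the following holds for $r\le L(p)$. Whatever the configuration at distance at least $r$ from a $\rho r\times r$ rectangle, the rectangle is crossed the long way by an open path with conditional probability at least $c$. The same holds for dual-open paths.
\end{proposition}

Let $e$ be an edge incident to the origin and $\calH_r$ the event that $\Lambda_r$ is crossed horizontally. Define
\[
\Delta(R):=\phi^1_{\Lambda_R,p_c}[\omega_e]-\phi^0_{\Lambda_R,p_c}[\omega_e],\qquad \Delta(r,R):=\Delta(R)/\Delta(r).
\]
The second quantity differs from that of \cite{DM,CDH} by a bounded factor. We choose this definition so that $\Delta(r,\rho)\Delta(\rho,R)=\Delta(r,R)$ holds exactly. The next statement combines items (ii), (iii) and (v) of \cite[Theorem~1.6]{DM}.

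\begin{proposition}[Mixing rate \cite{DM}]\label{prop:DM}
For $2\le2r\le R\le L(p)$,
\begin{equation}\label{eq:Dlow}
\phi^1_{\Lambda_R}[\omega_e]-\phi^0_{\Lambda_R}[\omega_e]\asymp\Delta(R),\qquad
\phi^1_{\Lambda_R}[\calH_r]-\phi^0_{\Lambda_R}[\calH_r]\asymp\Delta(r,R).
\end{equation}
Moreover, if $A$ depends on the edges of $\Lambda_r$ and $B$ on the edges with both endpoints outside $\Lambda_R$, then
\begin{equation}\label{eq:Dmix}
\big|\phi[A\,|\,B]-\phi[A]\big|\le C\Delta(r,R)\,\phi[A].
\end{equation}
\end{proposition}

\begin{proposition}[Mixing-rate exponent \cite{CDH,Pei}]\label{prop:iota}
We have $\Delta(r,R)=(r/R)^{\iota+o(1)}$ as $R/r\to\infty$, uniformly in $r\ge1$.
\end{proposition}

For $q=4$, this is \cite[Theorem~1.2]{CDH}, in the uniform version given by Section~6 and Lemma~2.7 there. For $q<4$, it is \cite[Theorem~1.1]{Pei}. Fix $\iota'\in(\iota,1)$. Then
\begin{equation}\label{eq:poly}
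c\,(r/R)^{\iota'}\le\Delta(r,R)\le C(r/R)^{1/4}\qquad\text{for }1\le r\le R.
\end{equation}

\begin{lemma}\label{lem:K}
There exists an integer $K\ge10$ such that the following holds when $Kr\le L(p)$. On the edges of $\Lambda_r$, the densities of $\phi^0_{\Lambda_{Kr}}$ and $\phi^1_{\Lambda_{Kr}}$ with respect to $\phi$ lie in $[\frac12,\frac32]$. That of $\phi^\xi_{\Lambda_{Kr}}$ lies in $[\frac16,6]$ for every $\xi$.
\end{lemma}

\begin{proof}
The free and wired measures are obtained from $\phi$ by closing or opening all edges of $\Lambda_{Kr+1}$ that are not in $\Lambda_{Kr}$. The first claim thus follows from \eqref{eq:Dmix} and \eqref{eq:poly}. On $\Lambda_r$, the density of $\phi^\xi_{\Lambda_{Kr}}$ with respect to $\phi^0_{\Lambda_{Kr}}$ is an increasing function. Comparing $\xi$ with the wired boundary conditions, this density is at least $\frac13$ at the empty configuration and at most $3$ at the full one.
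\end{proof}

This $K$ is fixed for the rest of the paper. For $h$ depending on $\Lambda_r(x)$, define the \emph{response}
\[
w(h):=\phi^1_{\Lambda_{Kr}(x)}[h]-\phi^0_{\Lambda_{Kr}(x)}[h].
\]
The box will be clear from the context. By Lemma~\ref{lem:K}, $|w(h)|\le\phi[|h|]$.

We will sometimes need to pass to bounded functions. Let $h$ be increasing with $\Var_\phi(h)\le\sigma^2$, let $a>0$, and let $\bar h$ be the projection of $h$ onto $[\phi[h]-\sigma/a,\phi[h]+\sigma/a]$. Then $\phi[|h-\bar h|]\le a\sigma$, and so
\begin{equation}\label{eq:clip}
\bar h\text{ and }h-\bar h\text{ are increasing},\qquad\osc(\bar h)\le2\sigma/a,\qquad w(\bar h)\ge w(h)-a\sigma.
\end{equation}

\subsection{Dirichlet forms}

\begin{lemma}\label{lem:dir}
For each of the three dynamics, with invariant measure $\mu$, we have $\calE(f)\le\frac14\calD_\mu(f)$.
\end{lemma}

\begin{proof}
For the heat-bath dynamics, $\calE(f)$ is the sum over $e$ of the expected variance of $f$ given the other edges, and the claim is immediate. For the other two, let $\mathcal F$ be generated by the labels of the vertices (activity or colour) and by the states of the edges that are not resampled. At equilibrium, conditionally on $\mathcal F$, the remaining edges are independent Bernoulli variables, and one step of the chain resamples them. Hence $\calE(f)=\bbE[\Var(f\,|\,\mathcal F)]$, and the Efron--Stein inequality concludes.
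\end{proof}

\subsection{A technical lemma on sub-Gaussian tails}

\begin{lemma}\label{lem:tail}
For $\Theta\ge1$ and $\delta\in(0,1)$, there exist $U,P_0>0$ with the following property. If $Y$ takes finitely many values and $\bbE[e^{Y^2/\Theta^2}]\le2$, then there exists $u\in[-U,U]$ such that
\[
\mathbb P[Y\ge u+\delta]\ge P_0\qquad\text{and}\qquad\bbE[(Y-u)_+]\le e\delta\,\mathbb P[Y\ge u+\delta].
\]
\end{lemma}

\begin{proof}
Let $T(t):=\mathbb P[Y\ge t]$, and let $t_*$ maximise $e^{t/\delta}T(t)$ over $\R$. Since $\mathbb P[|Y|\ge t]\le2e^{-t^2/\Theta^2}$ for $t\ge0$, we have $T(-2\Theta)\ge\frac12$. Hence
\[
e^{t_*/\delta}T(t_*)\ge\tfrac12e^{-2\Theta/\delta}.
\]
Using $T\le1$ and the Gaussian tail bound, this bounds $|t_*|$ from above in terms of $\Theta$ and $\delta$. It then bounds $T(t_*)$ from below. Set $u:=t_*-\delta$. By maximality,
\[
\bbE[(Y-u)_+]=\int_u^\infty T(t)\,dt\le T(t_*)\int_u^\infty e^{-(t-t_*)/\delta}\,dt=e\delta\,T(t_*).\qedhere
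\]
\end{proof}

\section{A quantitative FKG inequality and its implications}\label{sec:fkg}

\subsection{The inequality}
We show that two increasing functions have a covariance bounded from below as soon as each of them is affected by circuits in some annulus. Circuits in an annulus are always meant to surround its hole.

\begin{definition}
An increasing function $h$ with $\osc(h)\le1$ is \emph{$\eps$-sensitive to an annulus $A$} under a measure $\mu$ if
\[
\mu[h\,|\,E]-\mu[h\,|\,E^*]\ge\eps
\]
for all non-empty events $E,E^*$ depending on $A$ such that $E$ is increasing and implies an open circuit in $A$, while $E^*$ is decreasing and implies a dual-open circuit in $A$.
\end{definition}

Throughout Sections~3.1--3.3, assume $10Kr\le L(p)$ and let $\mu$ be admissible at scale $10Kr$. Set $A_1:=\Ann(r,2r)$. Let $A_2$ be either $\Ann(2Kr,4Kr)$ or $\Ann_{(6Kr,0)}(r,2r)$.

\begin{proposition}\label{prop:fkg}
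For every $\eps>0$ there exist $c(\eps),r_0(\eps)>0$ such that the following holds for $r\ge r_0(\eps)$. Let $h_1,h_2$ depend on $\Lambda_{10Kr}$. Assume that $h_1$ is $\eps$-sensitive to $A_1$ under $\mu$, and that $h_2$ is $\eps$-sensitive to $A_2$ under $\mu[\,\cdot\,|\,\zeta]$ for every configuration $\zeta$ on a subset of $\Lambda_{2r}$. Then
\[
\Cov_\mu(h_1,h_2)\ge c(\eps).
\]
\end{proposition}

For product measures, lower bounds on the covariance of increasing functions go back to Talagrand \cite{Tal}. Our proof is planar. It uses a variant of the boosting boundary conditions of \cite{DM}, which also appear in \cite[Section~6]{CDH}.

Sensitivity will be checked with the following lemma.

\begin{lemma}\label{lem:sens}
\textup{(a)} Let $y\in\{0,(6Kr,0)\}$, and let $h$ be increasing, depend on $\Lambda_r(y)$ and satisfy $\osc(h)\le1$. Then $h$ is $w(h)$-sensitive to $\Ann_y(r,2r)$, under $\mu$ conditioned on any edges outside $\Lambda_{Kr}(y)$.

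\textup{(b)} Let $g$ be increasing and depend on finitely many edges outside $\Lambda_{4Kr}$. Assume that $s:=\phi[g\,|\,\omega|_{\Lambda_{4Kr}}]$ satisfies $\osc(s)\le1$, and set
\[
v:=\phi[g\,|\,\Lambda_{2Kr}\text{ open}]-\phi[g\,|\,\Lambda_{2Kr}\text{ closed}].
\]
Then $s$ is $v$-sensitive to $\Ann(2Kr,4Kr)$, under $\phi$ conditioned on any edges of $\Lambda_{2r}$.
\end{lemma}

\begin{proof}
For (a), condition on $E$, on the outermost open circuit in the annulus, and on the edges outside it. Inside the circuit we obtain the wired measure conditioned on an increasing event. The conditional mean of $h$ is thus at least $\phi^1_{\Lambda_{Kr}(y)}[h]$. Dually, its mean given $E^*$ is at most $\phi^0_{\Lambda_{Kr}(y)}[h]$.

For (b), $s$ and $g$ have the same mean under all the conditionings involved. Argue in the same way with the innermost circuit and the edges inside it.
\end{proof}

\subsection{Gates}\label{sec:gates}
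Fix an integer $J\ge1$, and consider an annulus $\Ann_y(a,2a)$. For $0\le j\le J$, set $t_j:=ja/(10J)$ and
\[
Q_j:=y+\big[-\tfrac{9a}5-t_j,\tfrac{9a}5+t_j\big]\times\big[\tfrac{6a}5+t_j,\tfrac{9a}5-t_j\big].
\]
Let $Q_j^1,\dots,Q_j^4$ be the rotations of $Q_j$ about $y$ by multiples of $\pi/2$. These rectangles become longer and thinner as $j$ increases, so $Q^i_j\cup Q^i_{j+1}$ has the shape of a plus sign.

A \emph{cross} is such a pair of rectangles, one of which is declared primal and the other dual. Within a cross, a \emph{crossing} of $Q^i_{j+1}$ always goes the long way, and a crossing of $Q_j^i$ the short way. For each rectangle, fix one of the two sides parallel to the direction of crossing and call it the \emph{base}. The intersection of the two rectangles is the \emph{centre} of the cross. The four remaining pieces are its \emph{arms}, which are alternately primal and dual.

\begin{definition}
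A \emph{gate} consists of a cross, a set of edges $W$ and two configurations $\zeta\le\zeta'$ on $W$ such that:
\begin{itemize}
\item[(G1)] the primal rectangle has a self-avoiding crossing $\gamma$ which is open in $\zeta'$, and the dual rectangle has a self-avoiding dual crossing $\gamma^*$ which is dual-open in $\zeta$;
\item[(G2)] every edge of $W$ lies in one of the two rectangles, either on the corresponding crossing or between that crossing and the base;
\item[(G3)] $\zeta$ and $\zeta'$ agree outside the centre.
\end{itemize}
\end{definition}

Proposition~\ref{prop:fkg} rests on two lemmas. We state them, deduce the proposition, and prove them in the next subsection. In both, $\mu$ is a measure on a finite graph, and $r$ is large in terms of $J$.

\begin{lemma}\label{lem:gate}
For every $\eps>0$ there exist $J$ and $c>0$ such that the following holds. Let $(A,\mu')$ be either $(A_1,\mu)$, or $(A_2,\mu$ conditioned on some edges of $\Lambda_{2r})$. Let $h$ be $\eps$-sensitive to $A$ under $\mu'$. Then there exists a random gate $(\zeta,\zeta')$ in $A$, defined on an event $\calG$ of probability at least $c$, such that for every increasing function $\rho$,
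\[
\Cov_{\mu'}(h,\rho)\ge\bbE\big[\one_\calG\,\big(\mu'[\rho\,|\,\zeta']-\mu'[\rho\,|\,\zeta]\big)\big].
\]
\end{lemma}

\begin{lemma}\label{lem:two}
There exists $c=c(J)>0$ such that, for all gates $(\zeta,\zeta')$ in $A_1$ and $(\eta,\eta')$ in $A_2$,
\[
\mu[\zeta',\eta']\,\mu[\zeta,\eta]\ge(1+c)\,\mu[\zeta',\eta]\,\mu[\zeta,\eta'].
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:fkg}]
The statement involves only finitely many local quantities, so the case $\mu=\phi$ follows from that of finite graphs by taking a limit and halving $\eps$. By Lemma~\ref{lem:gate} applied to $h_1$, with $\rho=h_2$, it suffices to show that
\begin{equation}\label{eq:goal}
\mu[h_2\,|\,\zeta']-\mu[h_2\,|\,\zeta]\ge c
\end{equation}
for every gate $(\zeta,\zeta')$ in $A_1$. Let $\mu':=\mu[\,\cdot\,|\,\zeta]$, and let $\rho$ be the density of $\mu[\,\cdot\,|\,\zeta']$ with respect to $\mu'$ on the remaining edges. By \eqref{eq:supermod}, $\rho$ is increasing. Since $h_2$ is increasing, the left-hand side of \eqref{eq:goal} is at least $\Cov_{\mu'}(h_2,\rho)$.

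We apply Lemma~\ref{lem:gate} again, now to $h_2$ under $\mu'$. It remains to bound $\mu'[\rho\,|\,\eta']-\mu'[\rho\,|\,\eta]$ from below for a gate $(\eta,\eta')$ in $A_2$. By Bayes' rule and Lemma~\ref{lem:K},
\[
\mu'[\rho\,|\,\eta]=\frac{\mu[\eta\,|\,\zeta']}{\mu[\eta\,|\,\zeta]}=\frac{\mu[\zeta'\,|\,\eta]\,\mu[\zeta]}{\mu[\zeta']\,\mu[\zeta\,|\,\eta]}\ge6^{-4}.
\]
The same identity for $\eta'$, together with Lemma~\ref{lem:two}, gives $\mu'[\rho\,|\,\eta']\ge(1+c)\mu'[\rho\,|\,\eta]$.
\end{proof}

\subsection{Proofs of the two lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:gate}]
Let $H^i_j$ and $V^i_j$ be the events that $Q^i_j$ has an open crossing in the long and in the short direction, respectively. The event $E:=\bigcap_iH^i_j$ implies an open circuit, and $E^*:=\bigcap_i(V^i_j)^{\mathsf c}$ implies a dual-open circuit. By Proposition~\ref{prop:rsw} and FKG, both have $\mu'$-probability at least a constant $c_0>0$, independent of $J$. The functions $\sum_i\one_{H^i_j}-\one_E$ and $\sum_i\one_{V^i_j}+\one_{E^*}$ are increasing. Hence, by FKG and sensitivity, for every $j$,
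\begin{equation}\label{eq:sumcov}
\sum_{i=1}^4\Cov_{\mu'}\big(h,\one_{H^i_j}+\one_{V^i_j}\big)\ge\Cov_{\mu'}(h,\one_E)-\Cov_{\mu'}(h,\one_{E^*})\ge c_0\eps.
\end{equation}

Let $\mu''$ be the measure with the positive increasing density $1+\frac12(h-\mu'[h])$ with respect to $\mu'$. Then $\mu''[\rho]-\mu'[\rho]=\frac12\Cov_{\mu'}(h,\rho)$ for every $\rho$. Consider the $8J$ numbers
\begin{equation}\label{eq:8J}
\mu''[H^i_{j+1}]-\mu'[H^i_j]\quad\text{and}\quad\mu''[V^i_j]-\mu'[V^i_{j+1}],\qquad 1\le i\le4,\ 0\le j<J.
\end{equation}
By \eqref{eq:sumcov} and telescoping, their sum is at least $Jc_0\eps/2-8$. Choose $J\ge32/(c_0\eps)$. Then one of them is at least $c_0\eps/32$. If it is of the first kind, declare $Q^i_{j+1}$ primal and $Q^i_j$ dual; otherwise do the opposite. In any coupling of $\omega\sim\mu'$ and $\omega'\sim\mu''$, consider the event
\[
\calG:=\{\omega'\text{ has an open crossing of the primal rectangle, }\omega\text{ a dual-open crossing of the dual one}\}.
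\]
By planar duality, $\calG$ has probability at least $c_0\eps/32$.

We use the coupling that reveals edges one at a time, sampling the two states of each edge from their conditional laws with a common uniform variable. If $\zeta_0\le\zeta_0'$ are the configurations revealed so far, then FKG gives
\begin{equation}\label{eq:dom}
\mu''[\,\cdot\,|\,\zeta_0']\succeq\mu'[\,\cdot\,|\,\zeta_0']\succeq\mu'[\,\cdot\,|\,\zeta_0].
\end{equation}
The coupling is therefore increasing. First explore the primal rectangle from its base, to find the open crossing of $\omega'$ closest to the base. Then explore the dual rectangle from its base, to find the dual-open crossing of $\omega$ closest to the base. Let $\zeta_0\le\zeta_0'$ be the revealed configurations at the end. On $\calG$, they satisfy (G1) and (G2). By \eqref{eq:dom}, for $\rho$ increasing,
\[
\tfrac12\Cov_{\mu'}(h,\rho)=\bbE\big[\mu''[\rho\,|\,\zeta'_0]-\mu'[\rho\,|\,\zeta_0]\big]\ge\bbE\big[\one_\calG\big(\mu'[\rho\,|\,\zeta_0']-\mu'[\rho\,|\,\zeta_0]\big)\big].
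\]

Finally, let $(\zeta,\zeta')$ be equal to $(\zeta_0,\zeta_0')$ in the centre, to $(\zeta_0',\zeta_0')$ in the primal arms, and to $(\zeta_0,\zeta_0)$ in the dual arms. This is a gate. Since $\zeta_0\le\zeta\le\zeta'\le\zeta_0'$, the last inequality remains true for it.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:two}]
Write $\gamma_1,\gamma_1^*$ and $\gamma_2,\gamma_2^*$ for the crossings of the two gates. Let $\chi$ be the configuration on the edges that belong to neither gate.

\emph{Step 1: linking the gates.} The two crosses are disjoint topological discs, and their arms alternate in type. We may therefore choose four disjoint polygonal tubes in $\Lambda_{10Kr}$, of width at least $cr/J$ and length at most $Cr$, as follows. Each tube joins an arm of the first cross to an arm of the same type of the second. It enters each of these two arms through the side opposite to the base, runs straight across it, and stops slightly beyond. It meets the crosses nowhere else.

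Let $\mathrm{Link}$ be the event that each primal tube contains a path open in $\chi$ from $\gamma_1$ to $\gamma_2$, and each dual tube contains a path dual-open in $\chi$ from $\gamma_1^*$ to $\gamma_2^*$. We claim that
\begin{equation}\label{eq:link}
\mu[\mathrm{Link}\,|\,\zeta',\eta']\ge c(J).
\end{equation}

Consider a primal tube $T$. The paths $\gamma_1$ and $\gamma_2$ cut off its two ends. Let $\Omega$ be the component of $T\setminus(\gamma_1\cup\gamma_2)$ that contains the middle of $T$. By (G2), $\Omega$ contains no edge of the gates. Each component of $T\setminus\Omega$ is attached to $\Omega$ along a single piece of $\gamma_1$ or $\gamma_2$, and these pieces are open. Thus, whatever the other edges, the boundary conditions on $\Omega$ dominate those obtained from $\phi^0_T$ by opening all edges outside $\Omega$. The conditional probability that $\Omega$ contains an open path from $\gamma_1$ to $\gamma_2$ is then at least the $\phi_T^0$-probability that an open path runs along $T$ across both arms. This is at least $c(J)$, by Proposition~\ref{prop:rsw} and FKG.

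By (G3), the pieces of $\gamma_1^*$ and $\gamma_2^*$ in the dual arms are dual-open in $\zeta'$ and $\eta'$. The same argument therefore applies to the dual tubes. Treating the four tubes one after the other gives \eqref{eq:link}.

\emph{Step 2: a strict inequality on $\mathrm{Link}$.} By \eqref{eq:supermod},
\[
D(\chi):=k(\zeta',\eta',\chi)+k(\zeta,\eta,\chi)-k(\zeta',\eta,\chi)-k(\zeta,\eta',\chi)\ge0.
\]
Suppose that $\chi\in\mathrm{Link}$, and let $x,x'$ be the endpoints on $\gamma_1$ of the two open linking paths. They are connected in $(\zeta',\eta,\chi)$ by $\gamma_1$. They are also connected in $(\zeta,\eta',\chi)$, by the linking paths and $\gamma_2$.

In $(\zeta,\eta,\chi)$, the two dual linking paths form a closed dual-open curve with parts of $\gamma_1^*$ and $\gamma_2^*$. This curve meets the primal rectangle of the first cross only along $\gamma_1^*$, where it goes from one dual arm to the other. Since $x$ and $x'$ lie in opposite primal arms, the curve separates them. So $x$ and $x'$ are not connected in $(\zeta,\eta,\chi)$.

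Identifying $x$ with $x'$ thus lowers $k(\zeta,\eta,\chi)$ by one and leaves the other three terms of $D$ unchanged. Applying \eqref{eq:supermod} after this identification gives $D(\chi)\ge1$.

\emph{Step 3: conclusion.} Define functions of $\chi$ by
\[
\rho_1:=\frac{\mu[\zeta',\eta,\chi]}{\mu[\zeta,\eta,\chi]},\qquad\rho_2:=\frac{\mu[\zeta,\eta',\chi]}{\mu[\zeta,\eta,\chi]}.
\]
They are increasing by \eqref{eq:supermod}, and $\mu[\zeta',\eta',\chi]\,q^{-D(\chi)}=\mu[\zeta,\eta,\chi]\rho_1\rho_2$. Sum over $\chi$ and apply FKG to $\mu[\,\cdot\,|\,\zeta,\eta]$ to get
\[
\mu[\zeta',\eta']\;\mu\big[q^{-D}\,\big|\,\zeta',\eta'\big]\ge\frac{\mu[\zeta',\eta]\,\mu[\zeta,\eta']}{\mu[\zeta,\eta]}.
\]
By Steps 1 and 2, $\mu[q^{-D}\,|\,\zeta',\eta']\le1-(1-\frac1q)c(J)$, which proves the lemma.
\end{proof}

\subsection{Comparing near and far boundary conditions}\label{sec:far}
Fix $m$ with $100Km\le L(p)$. Set $R:=20Km$ and
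\[
S(h):=\phi^1_{\Lambda_R}[h]-\phi^0_{\Lambda_R}[h].
\]
The functional $S$ is linear, vanishes on constants, and is non-negative on increasing functions. Since $\Lambda_R\subset\Lambda_{2R}(x)$ for $x\in\Lambda_m$, \eqref{eq:Dlow} and \eqref{eq:poly} give
\begin{equation}\label{eq:Slow}
S(\omega_e)\ge c\Delta(R)\qquad\text{and}\qquad S(\one_{\calH_r(x)})\ge c\Delta(r,R)
\end{equation}
for edges $e$ of $\Lambda_m$, for $x\in\Lambda_m$ and for $r\le m$. Here $\calH_r(x)$ is the translate of $\calH_r$ by $x$.

\begin{proposition}\label{prop:harnack}
There exists $C_1\ge1$ such that, for $r\le m$, $x\in\Lambda_m$ and $h$ depending on $\Lambda_r(x)$,
\begin{equation}\label{eq:Sup}
|S(h)|\le C_1\Delta(r,R)\,\phi[|h|].
\end{equation}
For every $\eps\in(0,1)$, there exist $C_\eps$ and $r_1(\eps)$ such that, if moreover $h$ is increasing and $r\ge r_1(\eps)$,
\begin{equation}\label{eq:harnack}
w(h)\le\eps\sqrt{\Var_\phi(h)}+C_\eps\,\frac{S(h)}{\Delta(r,R)}.
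\end{equation}
None of these constants depends on $m$.
\end{proposition}

\begin{proof}
Let $E_1$ and $E_0$ be the events that the edges of $\Lambda_{R+1}$ not in $\Lambda_R$ are all open and all closed, respectively. The function
\[
g:=\frac{\one_{E_1}}{\phi[E_1]}-\frac{\one_{E_0}}{\phi[E_0]}
\]
is increasing and centred, and $S(h)=\phi[hg]$. Let $s$ be the conditional expectation of $g$ given the edges of $\Lambda_{4Kr}(x)$. By \eqref{eq:Dmix}, applied between $\Lambda_{4Kr}(x)$ and $\Lambda_{R/2}(x)$, and by \eqref{eq:poly}, we have $|s|\le C_1\Delta(r,R)$. As $S(h)=\phi[hs]$, this gives \eqref{eq:Sup}.

Next, the covariance of $g$ with an event depending on $\Lambda_{2Kr}(x)$ is at most the oscillation of the conditional expectation of $g$ given that box. By \eqref{eq:Slow},
\[
\phi[g\,|\,\Lambda_{2Kr}(x)\text{ open}]-\phi[g\,|\,\Lambda_{2Kr}(x)\text{ closed}]\ge S(\one_{\calH_r(x)})\ge c\Delta(r,R).
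\]
By Lemma~\ref{lem:sens}(b), the function $h_2:=s/(2C_1\Delta(r,R))$ is therefore $c$-sensitive to $\Ann_x(2Kr,4Kr)$ under $\phi$ conditioned on any edges of $\Lambda_{2r}(x)$.

Let $\sigma^2:=\Var_\phi(h)$. We may assume that $w(h)>\eps\sigma$. Let $\bar h$ be given by \eqref{eq:clip} with $a=\eps/2$. By Lemma~\ref{lem:sens}(a), $h_1:=\eps\bar h/(4\sigma)$ is $(\eps^2/8)$-sensitive to $\Ann_x(r,2r)$. Proposition~\ref{prop:fkg}, translated by $x$, gives
\[
S(h)\ge S(\bar h)=\Cov_\phi(\bar h,s)\ge c(\eps)\,\sigma\,\Delta(r,R).
\]
Since $w(h)=w(h-\phi[h])\le\sigma$, this proves \eqref{eq:harnack}.
\end{proof}

\section{The test function}\label{sec:test}

Let $B_\ell(x)$ be the set of edges whose lower or left endpoint lies in $x+[0,\ell)^2$, and let $B_\ell:=B_\ell(0)$. The blocks $B_\ell(x)$ with $x\in\ell\Z^2$ partition the edges of $\Z^2$, and $B_\ell(x)\subset\Lambda_\ell(x)$. The following proposition is the core of the paper.

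\begin{proposition}\label{prop:test}
There exist integers $\ell_0\ge1$, $H\ge2$ and constants $c,C,\eps>0$ such that the following holds. For every $m=\ell_0H^k$ with $100Km\le L(p)$, there exists a non-constant increasing function $f$ of the edges of $B_m$ with
\[
\osc(f)\le C\,S(f)\qquad\text{and}\qquad\frac{S(f)^2}{\calD(f)}\ge c\,m^{2+\eps}\Delta(m)^2,
\]
where $S$ is the functional of Section~\ref{sec:far}.
\end{proposition}

The number of open edges in $B_m$ satisfies the second inequality with $\eps=0$. Fix $m$ for the rest of the section. All constants will be independent of $m$.

\subsection{The amplitude}
Below, scales divide one another and divide $m$. Let $h$ depend on $B_\ell$, and let $h_x$ be its translate by $x$. For a multiple $\ell'$ of $\ell$, set
\[
\Sigma_{\ell'}h:=\sum_{x\in\ell\Z^2\cap[0,\ell')^2}h_x,
\]
which depends on $B_{\ell'}$. Define the \emph{amplitude} of $h$ by
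\[
b_\ell(h):=\Big(\frac\ell m\Big)^2\,\frac{S(\Sigma_mh)}{\Delta(\ell,R)}.
\]
This is the average of $S(h_x)/\Delta(\ell,R)$ over the blocks of $B_m$. We have two exact identities:
\begin{equation}\label{eq:exact}
b_{\ell'}(\Sigma_{\ell'}h)=(\ell'/\ell)^2\,\Delta(\ell,\ell')\,b_\ell(h),\qquad\calD(\Sigma_{\ell'}h)=(\ell'/\ell)^2\,\calD(h).
\end{equation}
The second holds because the summands depend on disjoint sets of edges. Exactness matters, since the gain at each scale will be too small to absorb the loss of a constant.

We measure fluctuations by the sub-Gaussian seminorm
\[
\|h\|:=\inf\big\{\sigma>0:\ \phi\big[e^{(h-\phi[h])^2/\sigma^2}\big]\le2\big\},
\]
which satisfies $\sqrt{\Var_\phi(h)}\le\|h\|\le2\osc(h)$. See \cite[Sections~2.5--2.6]{Ver} for its standard properties. Averaging Proposition~\ref{prop:harnack} over the blocks gives
\begin{align}
|b_\ell(h)|&\le C_1\,\phi[|h|],\label{eq:b1}\\
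w(h)&\le\eps\|h\|+C_\eps\,b_\ell(h)\qquad\text{for $h$ increasing and $\ell\ge r_1(\eps)$.}\label{eq:b2}
\end{align}

\subsection{Summing}
Summation reduces the ratio of the fluctuations to the amplitude, until it reaches a fixed threshold. This is where we use $\iota<1$.

\begin{lemma}\label{lem:sum}
There exist integers $M\ge2$, $\ell_0\ge1$ and a constant $\Theta\ge1$ such that the following holds. Let $h$ be an increasing function of $B_\ell$ with $\ell\ge\ell_0$ and $\|h\|\le\theta\,b_\ell(h)$. Then
\[
\|\Sigma_{M\ell}h\|\le\big(\tfrac\theta2+\tfrac\Theta4\big)\,b_{M\ell}(\Sigma_{M\ell}h).
\]
\end{lemma}

\begin{proof}
For any boundary conditions $\xi$, both $\phi^\xi_{\Lambda_{K\ell}}[h]$ and $\phi[h]$ lie between the free and the wired means of $h$. They therefore differ by at most $w(h)$. By Lemma~\ref{lem:K}, the seminorm of $h$ under $\phi^\xi_{\Lambda_{K\ell}}$ is at most $C\|h\|$. Hence
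\begin{equation}\label{eq:mgf}
\phi^\xi_{\Lambda_{K\ell}}\big[e^{\lambda(h-\phi[h])}\big]\le\exp\big(|\lambda|w(h)+C\lambda^2\|h\|^2\big)\qquad\text{for all }\lambda\in\R.
\end{equation}

Split the $M^2$ summands into classes according to the value of $x$ modulo $(2K+2)\ell$. If $x\ne x'$ are in the same class, then $B_\ell(x')$ lies outside $\Lambda_{K\ell}(x)$. Applying \eqref{eq:mgf} to one summand at a time, the centred sum over a class has Laplace transform at most $\exp(M^2|\lambda|w(h)+CM^2\lambda^2\|h\|^2)$. Its seminorm is thus at most $C(M^2w(h)+M\|h\|)$. Adding up the classes and using \eqref{eq:b2}, we find
\[
\|\Sigma_{M\ell}h\|\le C\big(M\theta+M^2\eps\theta+M^2C_\eps\big)\,b_\ell(h).
\]
On the other hand, $b_{M\ell}(\Sigma_{M\ell}h)\ge cM^{2-\iota'}b_\ell(h)$ by \eqref{eq:exact} and \eqref{eq:poly}. Therefore
\[
\|\Sigma_{M\ell}h\|\le C\big(M^{\iota'-1}\theta+M^{\iota'}\eps\theta+M^{\iota'}C_\eps\big)\,b_{M\ell}(\Sigma_{M\ell}h),
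\]
with $C$ independent of $M$ and $\eps$. Choose $M$ so that $CM^{\iota'-1}\le\frac14$, then $\eps$ so that $CM^{\iota'}\eps\le\frac14$. Finally, take $\ell_0\ge r_1(\eps)$ and $\Theta\ge4CM^{\iota'}C_\eps$.
\end{proof}

\subsection{Truncating}
Set $\delta:=1/(24eC_1)$, and let $U$ and $P_0$ be given by Lemma~\ref{lem:tail} for $\Theta$ and $\delta$.

\begin{lemma}\label{lem:trunc}
Let $h$ be an increasing function of $B_\ell$. Set $X:=\Sigma_{\ell'}h$ and $\beta:=b_{\ell'}(X)$. Assume that
\begin{equation}\label{eq:hyp}
\beta>0,\qquad\|X\|\le\Theta\beta,\qquad9K^2\osc(h)\le\delta\beta.
\end{equation}
Then there exists an increasing function $h'$ of $B_{\ell'}$ such that $b_{\ell'}(h')>0$,
\[
\osc(h')\le4U\,b_{\ell'}(h')\qquad\text{and}\qquad\frac{b_{\ell'}(h')^2}{\calD(h')}\ge\Big(1+\frac{P_0}{12}\Big)\frac{\beta^2}{\calD(X)}.
\]
\end{lemma}

\begin{proof}
Let $Y:=(X-\phi[X])/\beta$, so that $b_{\ell'}(Y)=1$. Lemma~\ref{lem:tail}, applied to $Y$ and to $-Y$, gives $u_-,u_+\in[-U,U]$ such that
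\begin{equation}\label{eq:P}
P:=\phi[Y\ge u_++\delta]+\phi[Y\le u_--\delta]\ge P_0,\qquad\phi\big[(Y-u_+)_++(u_--Y)_+\big]\le e\delta P.
\end{equation}
We have $u_-\le u_+$. Indeed, otherwise $|Y-u_+|\le(Y-u_+)_++(u_--Y)_+$, and \eqref{eq:b1} would give $1=b_{\ell'}(Y-u_+)\le2e\delta C_1<1$. In particular, the two events defining $P$ are disjoint and $P\le1$.

Let $h'$ be the projection of $Y$ onto $[u_-,u_+]$. It is an increasing function. By \eqref{eq:b1} and \eqref{eq:P},
\begin{equation}\label{eq:loss}
b_{\ell'}(h')\ge1-C_1\phi[|Y-h'|]\ge1-P/24.
\end{equation}
Since $\osc(h')\le2U$, the first claim follows.

We turn to $\calD(h')$. Fix an edge $e$ of $B_{\ell'}$, and let $B_\ell(x)$ be its block. Write $Y=Y_{\rm near}+Y_{\rm far}$, where $Y_{\rm near}$ collects the summands whose blocks meet $\Lambda_{K\ell}(x)$. There are at most $9K^2$ of them, so $\osc(Y_{\rm near})\le\delta$ by \eqref{eq:hyp}. The event
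\[
F:=\{Y_{\rm far}+\min Y_{\rm near}\ge u_+\}\cup\{Y_{\rm far}+\max Y_{\rm near}\le u_-\}
\]
depends only on edges outside $\Lambda_{K\ell}(x)$. It contains both events defining $P$, so $\phi[F]\ge P$.

On $F$ we have $\nabla_eh'=0$, and in all cases $|\nabla_eh'|\le|\nabla_eY|$. Moreover, $\nabla_eY=\nabla_eh_x/\beta$ depends only on $\Lambda_\ell(x)$. Lemma~\ref{lem:K} therefore gives
\[
\phi[(\nabla_eh')^2]\le\phi[(\nabla_eY)^2(1-\one_F)]\le(1-P/6)\,\phi[(\nabla_eY)^2].
\]
Summing over $e$ yields $\calD(h')\le(1-P/6)\calD(X)/\beta^2$. Combine this with \eqref{eq:loss} and
\[
\frac{(1-P/24)^2}{1-P/6}\ge\frac{1-P/12}{1-P/6}\ge1+\frac P{12}.\qedhere
\]
\end{proof}

\subsection{Iterating}

\begin{proof}[Proof of Proposition~\ref{prop:test}]
Let $\ell_0$ be given by Lemma~\ref{lem:sum}, and let $f_0$ be the number of open edges in $B_{\ell_0}$. By \eqref{eq:Slow}, $b_{\ell_0}(f_0)\ge c\,\ell_0^2\Delta(\ell_0)$, while $\osc(f_0)=\calD(f_0)=2\ell_0^2$. We may thus fix a constant $A\ge4U$ with $\osc(f_0)\le A\,b_{\ell_0}(f_0)$.

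Next, choose $H=M^I$ with $I$ so large that
\begin{equation}\label{eq:H}
2^{-I}\cdot2A\le\Theta/2\qquad\text{and}\qquad9K^2A\le\delta H^2\Delta(\ell,H\ell)\quad\text{for all }\ell\ge1.
\end{equation}
The second condition can be met thanks to \eqref{eq:poly}. Note that $\Theta$, $\delta$, $U$, $P_0$ and $A$ were all fixed before $H$. Set $\ell_j:=\ell_0H^j$, so that $m=\ell_k$.

Suppose that $j<k$ and that $f_j$ is an increasing function of $B_{\ell_j}$ with $b_j:=b_{\ell_j}(f_j)>0$ and $\osc(f_j)\le Ab_j$. Then $\|f_j\|\le2Ab_j$. Let $X:=\Sigma_{\ell_{j+1}}f_j$ and $\beta:=b_{\ell_{j+1}}(X)$. Applying Lemma~\ref{lem:sum} $I$ times gives
\[
\|X\|\le(2^{-I}\cdot2A+\Theta/2)\,\beta\le\Theta\beta.
\]
By \eqref{eq:exact} and \eqref{eq:H}, we also have $\beta>0$ and $9K^2\osc(f_j)\le\delta\beta$. Lemma~\ref{lem:trunc} thus provides a function $f_{j+1}$ which satisfies the induction hypothesis. By \eqref{eq:exact} again,
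\[
\frac{b_{j+1}^2}{\calD(f_{j+1})}\ge\Big(1+\frac{P_0}{12}\Big)H^2\Delta(\ell_j,\ell_{j+1})^2\,\frac{b_j^2}{\calD(f_j)}.
\]

Define $\eps>0$ by $H^\eps=1+P_0/12$, and set $f:=f_k$. Multiplying the inequalities above, we obtain
\[
\frac{b_k^2}{\calD(f)}\ge\Big(\frac m{\ell_0}\Big)^{2+\eps}\Delta(\ell_0,m)^2\,\frac{b_0^2}{\calD(f_0)}\ge c\,m^{2+\eps}\Delta(m)^2.
\]
Finally, $b_k=S(f)/\Delta(m,20Km)\asymp S(f)$ by \eqref{eq:poly}.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{The relaxation time}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\mu$ be the invariant measure, and let $N:=\min\{n,L(p)\}$. For bounded $N$, the claim follows by taking the state of a single edge in \eqref{eq:var}. Otherwise, let $m$ be the largest number of the form $\ell_0H^k$ with $100Km\le N$, so that $m\asymp N$. Let $f$ be given by Proposition~\ref{prop:test}.

By Lemma~\ref{lem:K}, the density of $\mu$ with respect to $\phi$ on $\Lambda_m$ lies in $[\frac16,6]$. Together with Lemma~\ref{lem:dir} and \eqref{eq:Sup}, this gives
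\begin{equation}\label{eq:final}
\calE(f)\le\tfrac32\calD(f)\qquad\text{and}\qquad\Var_\mu(f)\ge\tfrac16\Var_\phi(f)\ge c\,S(f)^2.
\end{equation}
Hence $\trel\ge c\,m^{2+\eps}\Delta(m)^2$. By Proposition~\ref{prop:iota}, $m^2\Delta(m)^2=m^{2-2\iota+o(1)}=m^{\alpha/\nu+o(1)}$. Since $L(p)\asymp\xi(p)$, the theorem follows with $\eps/2$ in place of $\eps$.
\end{proof}

\subsection{The autocorrelation time of the energy}

\begin{proof}[Proof of Theorem~\ref{thm:int}]
Let $p=p_c$, and let $\mu$ be the measure on $\T_n$. We may assume that $n$ is large. Take $m\asymp n$ and $f$ as in the previous proof.

We first recall the standard bound on the specific heat. Let $e,e'$ be edges at distance $d\ge10$, and let $\Lambda,\Lambda'$ be the boxes of radius $d/4$ around them. Then $\Cov(\omega_e,\omega_{e'})$ equals the covariance of the conditional expectations of $\omega_e$ and $\omega_{e'}$ given the edges outside $\Lambda'$, plus a term that vanishes because $e$ lies outside $\Lambda'$. The second conditional expectation has oscillation at most $C\Delta(d)$, by \eqref{eq:Dlow}. So does the first, since $\Lambda$ is disjoint from $\Lambda'$ and the comparison between boundary conditions bounds the effect on $e$ of any conditioning outside $\Lambda$, \emph{provided that $\omega_e$ is first averaged inside $\Lambda$}. To carry out this averaging, let $g'$ be the conditional expectation of $\omega_{e'}$ given the edges outside $\Lambda'$, so that $\Cov(\omega_e,\omega_{e'})=\Cov(\omega_e,g')$ and $\osc(g')\le C\Delta(d)$.

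It is convenient to express the resulting estimate through densities. By Bayes' rule and finite energy, conditioning on $\omega_{e'}$ changes the law of the edges outside $\Lambda'$ by a density $1+O(\Delta(d))$ that is a function of $g'$. By Lemma~\ref{lem:cov} below, this yields
\begin{equation}\label{eq:cov}
\Cov(\omega_e,\omega_{e'})\le C\Delta(d)^2,
\end{equation}
both under $\mu$ and under $\phi$. By \eqref{eq:poly} and $\iota'<1$, we have $\sum_{d\le n}d\,\Delta(d)^2\le Cn^2\Delta(n)^2$. Consequently, if $Z$ is the number of open edges in $B_m((6Km,0))$,
\begin{equation}\label{eq:CH}
\Var_\mu(|\omega|)\le Cn^4\Delta(n)^2\qquad\text{and}\qquad\Var_\phi(Z)\le Cm^4\Delta(m)^2.
\end{equation}

We now bound $\Cov_\mu(f,|\omega|)$ from below, using Proposition~\ref{prop:fkg} with $r=m$. Since $\Lambda_{Km}\subset\Lambda_R$, we have $w(f)\ge S(f)\ge c\osc(f)$. By \eqref{eq:Dlow}, we also have $w(Z)\ge cm^2\Delta(m)$. By \eqref{eq:clip} and \eqref{eq:CH}, $Z$ has a truncation $\bar Z$ such that
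\[
\osc(\bar Z)\le Cm^2\Delta(m),\qquad w(\bar Z)\ge cm^2\Delta(m),
\]
and such that $|\omega|-\bar Z$ is increasing. By Lemma~\ref{lem:sens}(a), the functions $f/\osc(f)$ and $\bar Z/\osc(\bar Z)$ satisfy the hypotheses of Proposition~\ref{prop:fkg} with $A_2=\Ann_{(6Km,0)}(m,2m)$. Since $\osc(f)\ge S(f)$ and $\osc(\bar Z)\ge w(\bar Z)$, we get
\[
\Cov_\mu(f,|\omega|)\ge\Cov_\mu(f,\bar Z)\ge c\,S(f)\,m^2\Delta(m).
\]
Insert this in \eqref{eq:var}, and use \eqref{eq:final}, \eqref{eq:CH} and Proposition~\ref{prop:test}:
\[
\tint(|\omega|)\ge c\,\frac{S(f)^2}{\calD(f)}\ge c\,n^{2+\eps}\Delta(n)^2\ge c\,n^\eps C_H(n).\qedhere
\]
\end{proof}

It remains to justify \eqref{eq:cov}. This is a known estimate of Duminil-Copin and Manolescu. We restate it in the form in which it was used.

\begin{lemma}[{\cite[Lemma~5.3]{DM}}; see also {\cite[Lemma~6.3]{CDH}}]\label{lem:cov}
At $p=p_c$, two edges at distance $d\ge1$ have covariance at most $C\Delta(d)^2$ under $\phi$. Consequently, the same bound holds on $\T_n$.
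\end{lemma}

\begin{proof}
The bound under $\phi$ is the cited result. On the torus, let $\Lambda$ be the box of radius $n/3$ around $e$. If $d\le n/(10K)$, then
\[
\Cov_\mu(\omega_e,\omega_{e'})=\mu\big[\Cov_{\phi^\xi_\Lambda}(\omega_e,\omega_{e'})\big]+\Cov_\mu\big(\phi^\xi_\Lambda[\omega_e],\phi^\xi_\Lambda[\omega_{e'}]\big),
\]
where $\xi$ denotes the random boundary conditions induced on $\Lambda$. The last term is at most $C\Delta(n)^2$ by \eqref{eq:Dlow}. The first is handled by the coupling argument of \cite[Lemma~5.3 and Remark~5.5]{DM}, which takes place in two disjoint boxes of radius of order $d$ around $e$ and $e'$ and is uniform in the configuration outside them. For $d>n/(10K)$, that argument applies directly on the torus.
\end{proof}

Theorem~\ref{thm:main}, Theorem~\ref{thm:potts} and Sections~\ref{sec:prelim}--\ref{sec:test} do not use Lemma~\ref{lem:cov}.

\end{document}
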